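\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Tt}{\mathbf{T}}
\newcommand{\Qb}{\bar{\Qq}}
\newcommand{\GQ}{G_{\Qq}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sheaf}[1]{\mathcal{#1}}
\newcommand{\sF}{\sheaf{F}}
\newcommand{\sG}{\sheaf{G}}
\newcommand{\sL}{\sheaf{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\frob}{Fr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
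\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Counting sheaves with small trace fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{11G20, 11F70, 11F80, 14F20}

\keywords{Lisse $\ell$-adic sheaves, trace functions, Hecke fields,
  Maeda's conjecture, determinant method}

\begin{abstract}
  We show that a curve of given topological type over a field with $q$
  elements carries at most $(\log q)^{O(1)}$ geometrically irreducible
  tame $\ell$-adic sheaves of given rank whose Frobenius traces
  generate a number field of bounded degree, up to geometric
  isomorphism. Without the condition on the traces, the number of such
  sheaves is typically a power of $q$. Our bound is explicit in all
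  parameters, and under the Generalized Riemann Hypothesis it becomes
  polynomial in the degree. As an application to the function field
  analogue of Maeda's conjecture, almost all everywhere unramified cusp
  forms on $\GL_r$, for a curve of genus at least $2$, have a Hecke
  field of degree $\gg\log q$, even after twisting. Under GRH, the
  degree is at least $q^{1/14}$. The proof combines the
  quasi-orthogonality of trace functions with an $\ell$-adic
  determinant method.
\end{abstract}

\maketitle

\section{Introduction}

Families of arithmetic objects are often permuted by the absolute
Galois group $\GQ$ of $\Qq$. Once such a family has been counted, the
next question is how it splits into orbits. For classical cusp forms,
Maeda's conjecture~\cite{hm} and its variants predict that the orbits
are essentially as large as possible, so that the Hecke field of a
typical eigenform should have degree comparable to the dimension of the
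space. Much less is known. Serre~\cite{serre97} proved that the largest
degree in level $N$ tends to infinity with $N$. After work of
Royer~\cite{royer}, Murty and Sinha~\cite{ms}, and Lipnowski and
Schaeffer~\cite{ls}, the best lower bound we know for this largest
degree that holds for all prime levels is $\gg\log\log N$. It is due to
Bettin, Perret-Gentil and Radziwi\l\l~\cite{bpr}. For other groups, see
Shin and Templier~\cite{st}.
\par
This paper studies the same question for $\ell$-adic sheaves on a curve
over a field with $q$ elements, or equivalently for cusp forms over its
function field. Here much is known about the size of the families.
Deligne proved that bounding the rank and the ramification leaves
finitely many irreducible sheaves up to twist (see~\cite{ek}). Fouvry,
Kowalski and Michel~\cite{fkm} obtained a bound which is polynomial in
$q$, by viewing trace functions as a spherical code. Exact formulas,
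which show that the count really is a power of $q$, were found in
important cases by Drinfeld~\cite{drinfeld}, by Deligne and
Flicker~\cite{df} and by Yu~\cite{yu}.
\par
These results say nothing about the nature of the sheaves that are
being counted. For instance, the projective line minus four points
carries exactly $q$ sheaves of rank $2$ with principal unipotent local
monodromy. As Katz observed (see~\cite[\S 4]{fkm}), only a bounded
number of them are explicitly known, such as those coming from elliptic
surfaces, which have rational traces. Computations of
Kontsevich~\cite{kontsevich} suggest that the traces of a typical one
generate a field of degree about $q/4$, and Lam~\cite{lam-maeda} asked
how trace fields are distributed in general as the curve and $q$
vary. Our purpose is to prove, for every curve and every rank, that
very few tame sheaves have a small trace field.
\par
Let $k$ be a field with $q$ elements and of characteristic $p$, and let
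$X/k$ be a smooth geometrically connected curve. Let $g$ be the genus of
its smooth compactification, and $n$ the number of geometric points at
infinity. We write
$$
b=2g+\max(n-1,0)
$$
for the first Betti number of $X$. By a \emph{sheaf} we mean, unless
another prime is specified, a lisse $\Qb_{\ell_0}$-sheaf, for a fixed
prime $\ell_0\neq p$. We denote by $\Tt_r(X)$ the set of geometric
isomorphism classes of sheaves on $X$ which have rank $r$ and are
geometrically irreducible and tamely ramified.
\par
Every class contains a sheaf whose determinant has finite order. By the
work of Lafforgue~\cite{lafforgue}, the Frobenius traces of this sheaf
lie in a number field, and their conjugates under any $\sigma\in\GQ$
are again the traces of a sheaf. This defines an action of $\GQ$ on
$\Tt_r(X)$, which is recalled in Section~\ref{sec-proof}. The
\emph{degree} of a class is the size of its orbit. It is the degree of
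a number field $E(\sF)$, the \emph{trace field} of the class, which is
contained in the field generated by the Frobenius traces of any of its
members. For $d\geq 1$, we put
$$
N_r(X,d)=|\{\sF\in \Tt_r(X)\,\mid\, \deg(\sF)\leq d\}|.
$$
\par
Our main results are the following two bounds.

\begin{theorem}\label{th-main}
  There is an absolute constant $C$ such that, for all $X/k$ and all
  $r,d\geq 1$, we have
$$
N_r(X,d)\leq
\Bigl(C\,4^d r^3\Bigl(1+\frac{\log q}{b+1}\Bigr)\Bigr)^{h},
\quad\text{ where }\quad h=(b+1)r^2.
$$
In particular, $N_r(X,d)=O((\log q)^h)$ for fixed $b$, $r$ and $d$.
\end{theorem}

\begin{theorem}\label{th-grh}
  Assume GRH for the Dedekind zeta functions of the trace fields. Let
  $h$ be as above, and put $W=dr^2\log(3qhd)$. The number of orbits of
  size at most $d$ in $\Tt_r(X)$ is at most
$$
\bigl(C\,W^2(\log 3W)^4\bigr)^h,
$$
where $C$ is absolute. In particular, for fixed $b$, $r$ and $\eps>0$,
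we have
$$
N_r(X,d)\ll d^{2h+1+\eps}(\log q)^{2h+\eps}.
$$
\end{theorem}

\begin{remark}
  (1) The dependence on $q$ is the main point. The general bound
  of~\cite{fkm} is a power of $q$, as it must be. Theorem~\ref{th-main}
  replaces $q$ by $\log q$ as soon as the degree is bounded. It is
  uniform in the curve and in the characteristic, and the trace field
  is allowed to vary with the sheaf.
\par
(2) Tameness is automatic if $p>rd+1$, and the theorems are false
without it when $p$ is small. This is explained in
Section~\ref{sec-comments}, where we also discuss the sharpness of the
bounds.
\end{remark}

The closest earlier results are due to Lam and to Litt. In rank two and
in a fixed characteristic $p$, under a condition at infinity,
Lam~\cite{lam-bounded} proved that only finitely many fields of bounded
degree and unramified at $p$ occur as trace fields on curves of a given
type. For projective curves of genus two and for four-punctured lines,
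he also proved finiteness statements for the sheaves
themselves~\cite{lam-maeda}, under hypotheses on the trace field. Where
they apply, these are stronger than a bound by a power of $\log q$, but
they give no rate of growth for the degree. His arguments rely on
abelian schemes of $\GL_2$-type and on Shimura varieties, and so are
tied to rank two. In any rank, Litt~\cite{litt} showed that the
arithmetic representations of the fundamental group of a fixed curve
are $\ell$-adically discrete. We are not aware of an earlier bound of
size $q^{o(1)}$ for $N_r(X,d)$ in general, even for $d=1$.
\par
The proof compares two estimates for a single determinant
$$
\Delta=\det\bigl(t_{\sF_i}(x_j)\bigr)_{1\leq i,j\leq M},
$$
whose rows are the trace functions of the sheaves to be counted. As
in~\cite{fkm}, the Riemann Hypothesis over finite fields shows that
these functions are almost orthogonal. We may therefore choose the
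points $x_j$, over a small extension of $k$, so that $\Delta\neq 0$.
The Galois action makes $\Delta^2$ rational, and its logarithmic height
is $O(M\log (qM))$. On the other hand, the tame fundamental group has
$b+1$ generators, so that all the sheaves are points of an $\ell$-adic
space of dimension $h$, on which each trace is an analytic function.
If their trace fields are small, these points lie in few residue
discs. This forces $\Delta$ to have an $\ell$-adic valuation of size at
least $M^{1+1/h}$, and a bound for $M$ follows.
\par
The second estimate is the determinant method of Bombieri and
Pila~\cite{bp}, in the non-archimedean form of Heath-Brown~\cite{hb}.
For Theorem~\ref{th-grh} we use many primes at once, as
Salberger~\cite{salberger} does. Viewing sheaves as points of
$\ell$-adic deformation spaces goes back to de Jong~\cite{dejong} and
is central in~\cite{litt}. GRH serves only to produce small primes of
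degree one, a role it also plays in the work of Breuillard and
Varj\'u~\cite{bv} on random polynomials. What appears to be new is the
use of the determinant method to count Galois representations, with
quasi-orthogonality providing the non-vanishing.
\par
Our main application concerns a projective curve $X$ of genus
$g\geq 2$. The set $\Tt_r(X)$ then parameterizes the everywhere
unramified, absolutely cuspidal automorphic representations of $\GL_r$
over $k(X)$, up to twist by characters of the degree. Its size is
asymptotic to $q^{(g-1)r^2+1}$, by~\cite{yu}. A Hecke field can be large
for the trivial reason that the central character has large order, and
we use an invariant that disregards this.

\begin{definition}[Reduced degree]
  Let $X$ be projective. The group $\Tt_1(X)$ acts on $\Tt_r(X)$ by
  tensor product. The \emph{reduced degree} of $\sF\in\Tt_r(X)$ is the
  size of the $\GQ$-orbit of its image in $\Tt_r(X)/\Tt_1(X)$.
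\end{definition}

Thus the reduced degree is a lower bound for the degree of the Hecke
field of every unramified twist of the corresponding cusp form.

\begin{theorem}\label{th-maeda}
  Fix $g\geq 2$ and $r\geq 2$, and let $X$ run over the smooth
  projective geometrically connected curves of genus $g$ over all
  finite fields.
\par
\emph{(1)} There exists $c>0$ such that the proportion of elements of
$\Tt_r(X)$ of reduced degree at most $c\log q$ is $O(q^{-1})$.
\par
\emph{(2)} Assume GRH, and let
$$
0<\delta<\delta_{g,r}=\frac{(g-1)(r^2-1)}{(4g+2)r^2+1}.
$$
The proportion of elements of $\Tt_r(X)$ of reduced degree at most
$q^{\delta}$ tends to $0$ as $q\to+\infty$, uniformly in $X$.
\end{theorem}

We have $\delta_{g,r}\geq 3/41>1/14$, and $\delta_{g,r}$ tends to $1/4$
as $g$ and $r$ both grow. If $F$ denotes the size of the family, then
almost all its members have degree $\gg\log F$, and at least a fixed
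power of $F$ under GRH. The result over $\Qq$ quoted above provides one
form of degree $\gg \log\log F$. Theorem~\ref{th-maeda} is proved in
Section~\ref{sec-hecke}. There we also treat the four-punctured line,
and we bound the number of all pure tame sheaves with rational traces.

\subsection*{Notation}

We write $k_m$ for the extension of degree $m$ of $k$, and
$X_m=X\times k_m$. We view $\Qb$ as a subfield of $\Cc$, and fix an
embedding of $\Qb$ in $\Qb_{\ell}$ for every prime $\ell$. The
valuation $v_{\ell}$ on $\Qb_{\ell}$ is normalized by
$v_{\ell}(\ell)=1$. For an $\ell$-adic unit $\alpha$, we denote by
$\alpha^{\deg}$ the geometrically trivial sheaf of rank one on which
the Frobenius of $k$ acts by $\alpha$. The notations $A\ll B$ and
$A=O(B)$ have the same meaning. It is enough to prove the theorems for
integral $d$, and we assume throughout their proofs that $d$ is an
integer.

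\section{Determinants of traces}\label{sec-det}

This section involves no geometry. Let $\ell$ be a prime, and let
$\Gamma$ be a profinite group which is topologically generated by
$\gamma_1,\ldots,\gamma_s$. Fix $r\geq 1$ and put $h=sr^2$. A
\emph{representation} is a continuous homomorphism from $\Gamma$ to
$\GL_r(L)$, for some finite extension $L\subset\Qb_{\ell}$ of
$\Qq_{\ell}$. Its traces are integral, since $\Gamma$ is compact. We
say that it is \emph{of type $(e,f)$} if it is absolutely irreducible
and its traces lie in some extension of $\Qq_{\ell}$ with ramification
index at most $e$ and residue degree at most $f$.

\begin{theorem}[Divisibility of determinants]\label{th-det}
  Let $\rho_1,\ldots,\rho_M$ be representations, of which at least $M'$
  are of type $(e,f)$. For all $g_1,\ldots,g_M\in\Gamma$ and all real
  $\theta\geq 1$, we have
$$
v_{\ell}\Bigl(\det\bigl(\Tr\rho_i(g_j)\bigr)_{1\leq i,j\leq M}\Bigr)
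\geq \frac{h\theta}{re}\Bigl(M'-2(6\ell^f\theta)^h\Bigr).
$$
\end{theorem}

We first treat representations that lie in a single disc.

\begin{lemma}\label{lm-disc}
  Let $\mathcal{O}$ be the ring of integers of a finite extension of
  $\Qq_{\ell}$, and let $\rho_1,\ldots,\rho_N$ be representations with
  values in $\GL_r(\mathcal{O})$. Let $\eta>0$, and suppose that there
  are matrices $A_1,\ldots,A_s\in M_r(\mathcal{O})$ such that all
  entries of all the matrices $\rho_i(\gamma_t)-A_t$ have valuation at
  least $\eta$. For all $g_1,\ldots,g_N\in\Gamma$ and $\theta\geq 1$,
  we have
$$
v_{\ell}\Bigl(\det\bigl(\Tr\rho_i(g_j)\bigr)_{1\leq i,j\leq N}\Bigr)
\geq \eta h\theta\bigl(N-(6\theta)^h\bigr).
$$
\end{lemma}

\begin{proof}
  A closed submonoid of a profinite group is a subgroup, so the words
  in $\gamma_1,\ldots,\gamma_s$ with non-negative exponents are dense
  in $\Gamma$. The inequality is a closed condition on
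  $(g_1,\ldots,g_N)$, and we may therefore assume that each $g_j$ is
  such a word.
\par
Let $z_i\in\mathcal{O}^h$ be the vector of the entries of the matrices
$\rho_i(\gamma_t)-A_t$, for $1\leq t\leq s$. Expanding the word $g_j$,
we find a polynomial
$$
P_j(Z)=\sum_{\mu}c_{\mu,j}Z^{\mu}\in \mathcal{O}[Z_1,\ldots,Z_h],
$$
independent of $i$, such that $\Tr\rho_i(g_j)=P_j(z_i)$. By the
Cauchy--Binet formula, the determinant is the finite sum
$$
\sum_{\{\mu_1,\ldots,\mu_N\}}
\det\bigl(z_i^{\mu_a}\bigr)_{i,a}\,\det\bigl(c_{\mu_a,j}\bigr)_{a,j}
$$
over sets of $N$ distinct multi-indices. Each term has valuation at
least $\eta(|\mu_1|+\cdots+|\mu_N|)$. With $u=\lfloor h\theta\rfloor$,
the number of multi-indices with $|\mu|<h\theta$ is at most
$$
\binom{h+u}{h}\leq \Bigl(\frac{3(h+u)}{h}\Bigr)^h\leq (6\theta)^h.
$$
Hence at least $N-(6\theta)^h$ of the $\mu_a$ satisfy
$|\mu_a|\geq h\theta$, and the lemma follows.
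\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-det}]
  Let $\rho$ be of type $(e,f)$, with traces in $K$. Since $\rho$ is
  absolutely irreducible, $\rho(\Gamma)$ contains a basis of
  $M_r(\Qb_{\ell})$. The trace form is non-degenerate and takes values
  in $K$ on $\rho(\Gamma)$, so every element of $\rho(\Gamma)$ is a
  $K$-linear combination of this basis. The $K$-span of $\rho(\Gamma)$
  is therefore a central simple $K$-algebra of degree $r$. Over a local
  field, such an algebra is split by every extension of degree $r$. We
  take a \emph{totally ramified} extension $L/K$ of degree $r$. Then
  $\rho$ is conjugate to a representation with values in $\GL_r(L)$,
  and by compactness to one with values in $\GL_r(\mathcal{O}_L)$. The
  residue degree of $L$ is at most $f$, and the elements of its maximal
  ideal have valuation at least $1/(re)$.
\par
Choose such a model for $M'$ of the representations. Group them
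according to the reduction of
$(\rho(\gamma_1),\ldots,\rho(\gamma_s))$, which is an element of
$\bar{\Ff}_{\ell}^{\,h}$. This element lies in $\Ff_{\ell^j}^{\,h}$ for
some $j\leq f$, so the number of groups is at most
$$
\sum_{j=1}^{f}\ell^{jh}\leq 2\ell^{fh}.
$$
For a given group, let $A_1,\ldots,A_s$ be the entrywise Teichm\"uller
lifts of the common reductions. Their entries belong to the ring
$\mathcal{O}_L$ of each member of the group. Hence Lemma~\ref{lm-disc}
applies to the group, with $\eta=1/(re)$.
\par
Now take the Laplace expansion of the determinant with respect to the
partition of the rows into these groups and the remaining rows. Each
term is, up to sign, a product of one minor for each group and one
minor for the remaining rows. The last minor is integral, and
Lemma~\ref{lm-disc} applies to each of the others. Adding the
valuations gives the result.
\end{proof}

\begin{remark}
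  The elements $g_j$ are arbitrary, and the bound does not depend on
  how they are expressed in terms of the generators. This matters,
  since they will be Frobenius elements, for which no such expression
  is available.
\end{remark}

\section{Proof of the main results}\label{sec-proof}

We keep the notation $k$, $X$, $b$, $r$ and $h=(b+1)r^2$ of the
introduction. We use the following theorem of
Lafforgue~\cite[Th.~VII.6]{lafforgue}. Let $\sF$ be an irreducible
sheaf of rank $r$ on $X$ whose determinant has finite order. For a
closed point $x$, let $P_x$ be the characteristic polynomial of the
Frobenius $\frob_x$ acting on $\sF$.
\begin{itemize}
\item[(L1)] The coefficients of all the $P_x$ lie in one number field.
\item[(L2)] If $\alpha$ is a root of $P_x$, then all the complex
  conjugates of $\alpha$ have modulus $1$, it is a unit at all finite
  places not above $p$, and $q^{r\deg x}\alpha$ is an algebraic
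  integer.
\item[(L3)] For every prime $\ell\neq p$ and every $\sigma\in\GQ$,
  there is an irreducible lisse $\Qb_{\ell}$-sheaf on $X$ whose
  characteristic polynomials are the $\sigma(P_x)$.
\end{itemize}
The sheaves in (L3) are the \emph{companions} of $\sF$. We write
$\sigma\sF$ for the companion with $\ell=\ell_0$, and $\sF_{\ell}$ for
the one with $\sigma=1$. The next lemma is standard.

\begin{lemma}\label{lm-companion}
  If $\sF$ is geometrically irreducible, or tame, then so are its
  companions.
\end{lemma}

\begin{proof}
  Let $\sG$ be a companion, attached to $\sigma$. It is geometrically
  semisimple and pure of weight $0$. By Deligne's
  theorem~\cite[Th.~3.3.1]{weilii}, the dimension of its algebra of
  geometric endomorphisms is the number of poles of modulus $q^{-1}$ of
  $L(\sG\otimes\check{\sG},T)$. This rational function is the conjugate
  by $\sigma$ of $L(\sF\otimes\check{\sF},T)$. If $\sF$ is
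  geometrically irreducible, the denominator of the latter divides
  $(1-T)(1-qT)$, so the dimension is $1$.
\par
Similarly, $L(\sF,T)$ and $L(\sG,T)$ have the same degree, so that
$\sF$ and $\sG$ have the same Euler characteristic. By the formula of
Grothendieck, Ogg and Shafarevich, the sums of their Swan conductors
are equal.
\end{proof}

We now attach canonical trace functions to a geometric isomorphism
class. Since $X$ has closed points of every sufficiently large degree,
we can fix a divisor $D=\sum n_x[x]$ of degree $1$ supported on $X$. A
geometrically irreducible sheaf $\sF$ of rank $r$ is \emph{normalized}
if
$$
\prod_x\det(\frob_x\mid\sF)^{n_x}=1.
$$
Its determinant then has finite order, because any sheaf of rank one is
the product of a character of finite order and a geometrically trivial
one~\cite[1.3.4]{weilii}. By Schur's Lemma, the members of a geometric
isomorphism class are the twists $\sF\otimes\alpha^{\deg}$ of any one
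of them. Each class therefore has a normalized member, which is unique
up to twist by $\zeta^{\deg}$ with $\zeta^r=1$. Consequently, for $m$
divisible by $r$, the trace function
$$
t_{\sF,m}\,:\, X(k_m)\longrightarrow \Qb
$$
of a normalized member depends only on the class. From now on, we
represent classes by normalized sheaves.
\par
Companions of normalized sheaves are normalized. By
Lemma~\ref{lm-companion}, the rule $\sF\mapsto\sigma\sF$ defines an
action of $\GQ$ on the classes of geometrically irreducible sheaves.
This action preserves $\Tt_r(X)$ and satisfies
\begin{equation}\label{eq-equivariance}
  t_{\sigma\sF,m}=\sigma\circ t_{\sF,m}.
\end{equation}
It does not depend on $D$. It is compatible with extension of $k$, with
determinants and with twists by sheaves of rank one, as one sees on
characteristic polynomials.
\par
Let $E(\sF)$ be the number field generated by the values of the
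functions $t_{\sF,m}$, for all $m$ divisible by $r$. By the Chebotarev
density theorem on $X_r$, these functions determine the class. The
orbit of $\sF$ is thus in bijection with the set of embeddings of
$E(\sF)$ in $\Qb$, and $\deg(\sF)=[E(\sF):\Qq]$. Finally, suppose that
some member of the class has its traces in a field $E'$. The product of
determinants above, computed for this member, is an element
$\beta\in E'$, and $t_{\sF,m}$ is $\beta^{-m/r}$ times its trace
function. Hence $E(\sF)\subset E'$, as claimed in the introduction.
\par
The following is the tame case of the relation used in~\cite{fkm}.

\begin{lemma}[Quasi-orthogonality]\label{lm-ortho}
  Let $\sF_1,\sF_2\in\Tt_r(X)$, and let $m$ be divisible by $r$. Put
  $\delta_{12}=1$ if the two classes are equal, and $\delta_{12}=0$
  otherwise. Then
$$
\Bigl|q^{-m}\sum_{x\in X(k_m)}t_{\sF_1,m}(x)\overline{t_{\sF_2,m}(x)}
-\delta_{12}\Bigr|\leq hq^{-m/2}.
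$$
\end{lemma}

\begin{proof}
  If the classes are equal, we take the same representative for both.
  By purity, the summand is the trace function of the tame sheaf
  $\sG=\sF_1\otimes\check{\sF}_2$, which has weight $0$ and rank $r^2$.
  In the trace formula, the group $H^2_c(X\times\bar{k},\sG)$ has
  dimension $\delta_{12}$ and contributes $\delta_{12}q^m$. The group
  $H^0_c$ vanishes unless $n=0$ and $\delta_{12}=1$, in which case it
  has dimension $1$ and contributes $1$. The Euler characteristic is
  $(2-2g-n)r^2$, so that $\dim H^1_c\leq br^2$ in all cases. By
  Deligne's theorem, $H^1_c$ contributes at most $br^2q^{m/2}$.
\end{proof}

For $M\geq 1$, we put
$$
\Lambda(M)=r^2\log q+3r\log(hM).
$$

\begin{proposition}[A non-zero determinant]\label{pr-nonzero}
  Let $\Sigma=\{\sF_1,\ldots,\sF_M\}$ be a non-empty finite
  $\GQ$-stable subset of $\Tt_r(X)$. There exist a multiple $m$ of $r$
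  and points $x_1,\ldots,x_M\in X(k_m)$ such that the determinant
$$
\Delta=\det\bigl(t_{\sF_i,m}(x_j)\bigr)_{1\leq i,j\leq M}
$$
has the following property: $(q^{rmM}\Delta)^2$ is a non-zero rational
integer, of absolute value at most $\exp(2M\Lambda(M))$. In particular,
\begin{equation}\label{eq-upper}
  \sum_{\ell\neq p}v_{\ell}(\Delta)\log\ell\leq M\Lambda(M),
\end{equation}
and all the terms of this sum are non-negative.
\end{proposition}

\begin{proof}
  Let $m$ be the least positive multiple of $r$ with $q^m>(hM)^2$, so
  that $q^m\leq q^r(hM)^2$. By Lemma~\ref{lm-ortho}, the Gram matrix of
  the functions $q^{-m/2}t_{\sF_i,m}$ differs from the identity by a
  matrix whose entries have modulus less than $1/M$. It is therefore
  invertible. The functions are thus linearly independent, and we can
  choose the $x_j$ so that $\Delta\neq 0$.
\par
By~(\ref{eq-equivariance}), each $\sigma\in\GQ$ permutes the rows of
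the matrix, so $\Delta^2\in\Qq$. By (L2), the entries become algebraic
integers after multiplication by $q^{rm}$, so $(q^{rmM}\Delta)^2\in\Zz$.
The entries have modulus at most $r$, and Hadamard's inequality gives
$$
\frac{1}{M}\log|q^{rmM}\Delta|\leq rm\log q+\log(r\sqrt{M})
\leq r^2\log q+(2r+\tfrac12)\log(hM)\leq \Lambda(M),
$$
where we used $r^2\leq h$.
\end{proof}

\begin{corollary}\label{cor-disc}
  If $\sF\in\Tt_r(X)$ has degree at most $d$, then
  $\log|\disc E(\sF)|\leq 2d\Lambda(d)$.
\end{corollary}

\begin{proof}
  Apply the proposition to the orbit of $\sF$. The integer
  $(q^{rmM}\Delta)^2$ is then the discriminant of the elements
  $q^{rm}t_{\sF,m}(x_j)$ of the ring of integers of $E(\sF)$. It is
  thus a non-zero multiple of $\disc E(\sF)$.
\end{proof}

We now bound the terms of~(\ref{eq-upper}) from below. For a prime
$\ell\neq p$, let $E_{\ell}(\sF)$ be the closure of $E(\sF)$ in
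$\Qb_{\ell}$.

\begin{proposition}\label{pr-divisible}
  Let $\Sigma$ and $\Delta$ be as in Proposition~\ref{pr-nonzero}, and
  let $\ell\neq p$. Suppose that, for $M'$ elements $\sF$ of $\Sigma$,
  the field $E_{\ell}(\sF)$ has ramification index at most $e$ and
  residue degree at most $f$. For all $\theta\geq 1$, we have
$$
v_{\ell}(\Delta)\geq
\frac{h\theta}{re}\Bigl(M'-2(6\ell^f\theta)^h\Bigr).
$$
\end{proposition}

\begin{proof}
  Let $\Gamma$ be the tame fundamental group of $X_r$. The tame
  fundamental group of $X\times\bar{k}$ is topologically generated by
  $b$ elements~\cite[XIII, Cor.~2.12]{sga1}. Adding a lift of
  Frobenius, we see that $\Gamma$ is topologically generated by $s=b+1$
  elements, and $sr^2=h$.
\par
For $\sF\in\Sigma$, Lemma~\ref{lm-companion} shows that the restriction
of $\sF_{\ell}$ to $X_r$ is an absolutely irreducible representation of
$\Gamma$. Its traces at Frobenius elements lie in $E(\sF)$. By the
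Chebotarev density theorem, all its traces lie in $E_{\ell}(\sF)$.
Since $r$ divides $m$, each $x_j\in X(k_m)$ defines a Frobenius element
$g_j\in\Gamma$, up to conjugacy, and the trace of $g_j$ on $\sF_{\ell}$
is $t_{\sF,m}(x_j)$. We conclude by Theorem~\ref{th-det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
  Choose $\ell\in\{2,3\}$ different from $p$, and put
$$
u=1+\frac{\log q}{b+1},\qquad \theta=200\,d^2r^3u,\qquad
M_0=4(6\cdot 3^d\theta)^h.
$$
We claim that $N_r(X,d)<M_0$. Since $d^23^d\leq 7\cdot 4^d$, this
implies the theorem.
\par
Suppose that the claim is false. By adding orbits one at a time, we
find a $\GQ$-stable set $\Sigma$ of classes of degree at most $d$ whose
size satisfies $M_0\leq M\leq M_0+d\leq 2M_0$.
Proposition~\ref{pr-divisible} applies with $M'=M$ and $e=f=d$, and
gives
$$
v_{\ell}(\Delta)\geq \frac{h\theta M}{2rd}.
$$
On the other hand,
$$
\log(hM)\leq \log(8h)+h\log(6\cdot 3^d\theta)\leq h(5d+\log\theta).
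$$
We insert both estimates in~(\ref{eq-upper}). Using $2/\log 2<3$ and
$r^2/h=1/(b+1)$, we obtain
$$
\theta\leq 3rd\Bigl(\frac{\log q}{b+1}+15rd+3r\log\theta\Bigr).
$$
But $\log\theta\leq\log 200+3(d+r+u-3)\leq 6dru$. The right-hand side
is therefore at most $(3+45+54)d^2r^3u<\theta$, which is a
contradiction.
\end{proof}

The factor $4^d$ arises because $\ell$ might be inert in the trace
field. To avoid it, we use primes of degree one. Let $E$ be a number
field whose zeta function satisfies GRH, and let $\pi_E(y)$ be the
number of its prime ideals of norm at most $y$. Lagarias and Odlyzko
proved (see~\cite[Th.~4]{serre81}) that
\begin{equation}\label{eq-pit}
  \pi_E(y)=\Li(y)+O\bigl(\sqrt{y}\,(\log|\disc E|+[E:\Qq]\log y)\bigr)
\end{equation}
for $y\geq 2$, with an absolute implied constant.

\begin{proof}[Proof of Theorem~\ref{th-grh}]
  All implied constants in this proof are absolute. Recall that
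  $W=dr^2\log(3qhd)$, so that $d\leq W$ and $r^2\leq W$. Let
$$
y=C_1W^2(\log 3W)^4,
$$
where $C_1$ is a large absolute constant. Note that
$\log y\ll(\log C_1)(\log 3W)$.
\par
Let $E$ be the trace field of a class of degree at most $d$. By
Corollary~\ref{cor-disc}, we have $\log|\disc E|\leq 6W$. Among the
prime ideals of $E$ of norm at most $y$, at most $d\sqrt{y}$ have
residue degree greater than $1$, and at most $d$ lie above $p$. At most
$6W/\log 2$ are ramified, since these divide the different. Together
with the error term in~(\ref{eq-pit}), these quantities are
$$
\ll W\sqrt{y}\log y\ll \frac{(\log C_1)^2}{\sqrt{C_1}}\,
\frac{y}{\log y}.
$$
If $C_1$ is large, it follows that $E$ has at least $y/(2\log y)$
places whose completion is $\Qq_{\ell}$ for some $\ell\leq y$ with
$\ell\neq p$.
\par
Let $R=\lceil 16(6y)^h\rceil$. We claim that there are fewer than $R$
orbits of size at most $d$. Suppose not, and let $\Sigma$ be the union
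of exactly $R$ of them, so that $M\leq dR$. Let $M_{\ell}$ be the
number of $\sF\in\Sigma$ with $E_{\ell}(\sF)=\Qq_{\ell}$. The elements
of an orbit with trace field $E$ correspond to the embeddings of $E$ in
$\Qb_{\ell}$. The contribution of this orbit to $M_{\ell}$ is thus the
number of places of $E$ with completion $\Qq_{\ell}$. Hence
$$
\sum_{\ell\leq y,\ \ell\neq p}M_{\ell}\geq \frac{Ry}{2\log y}.
$$
We apply Proposition~\ref{pr-divisible} to each of these primes, with
$e=f=\theta=1$ and $M'=M_{\ell}$. There are at most $2y/\log y$ of
them, so that
$$
\sum_{\ell\leq y,\ \ell\neq p}v_{\ell}(\Delta)\geq
\frac{h}{r}\,\frac{y}{\log y}\Bigl(\frac{R}{2}-4(6y)^h\Bigr)\geq
\frac{hyR}{4r\log y}.
$$
By~(\ref{eq-upper}), the same sum is
$$
\ll dR\,\Lambda(dR)\leq
dR\bigl(r^2\log q+3r\log(17hd)+3rh\log(6y)\bigr)\ll RhW\log y.
$$
We deduce that $y\ll rW(\log y)^2\leq W^{3/2}(\log y)^2$, and hence
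that $C_1\ll(\log C_1)^2$. This is false if $C_1$ is large enough,
which proves the claim.
\par
The number of orbits is therefore at most $(96y)^h$. The last statement
of the theorem follows, since each orbit has at most $d$ elements.
\end{proof}

\section{Comments}\label{sec-comments}

We first discuss the assumption of tameness. It cannot simply be
dropped. If $\psi$ is a non-trivial additive character of $k$, the
Artin--Schreier sheaves $\sL_{\psi(ax)}$ on $\Aa^1$, for $a\in k$, give
$q$ distinct classes of degree at most $p-1$. However, this phenomenon
is confined to small characteristics.

\begin{proposition}\label{pr-wild}
  A geometrically irreducible sheaf of rank $r$ and degree $d$ is tame
  if $p>rd+1$.
\end{proposition}

\begin{proof}
  Suppose that $\sF$ is not tame. Some wild inertia group then acts
  through a non-trivial finite $p$-group, so one of its elements
  $\gamma$ has a primitive $p$-th root of unity $\zeta$ as an
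  eigenvalue. By a theorem of Deligne~\cite[Th.~9.8]{constantes}, the
  character of $\sigma\sF$ on each inertia group is the conjugate by
  $\sigma$ of that of $\sF$. If $\sigma$ fixes the class of $\sF$, then
  $\sigma(\zeta)$ is also an eigenvalue of $\gamma$. Thus $\zeta$ has
  at most $r$ conjugates under a subgroup of index $d$ of $\GQ$, and
  $p-1\leq rd$.
\end{proof}

This applies in particular to the sheaves counted in~\cite{fkm} over a
large prime field. Fix $c\geq 3$ and $d$, and consider the
geometrically irreducible middle-extension sheaves on $\Aa^1/\Ff_p$
whose conductor, in the sense of~\cite{fkm}, is at most $c$. There are
at most $2p^c$ choices for their set of singularities. By
Theorem~\ref{th-main} and Proposition~\ref{pr-wild}, those of degree at
most $d$ fall into at most $p^{c+o(1)}$ classes as $p\to+\infty$,
whereas the bound of~\cite{fkm} for all classes is $p^{O(c^6)}$. The
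exponent $c$ is nearly optimal, since the Legendre symbols of the monic
squarefree polynomials of degree $c-2$ give $\gg p^{c-2}$ classes of
degree $1$.
\par
We add three remarks on the quality of the bounds.
\par
(1) Exponential growth in $b$ is necessary. For odd $p$, the projective
line minus $b+1$ rational points carries $2^b$ classes of rank one and
order dividing $2$. Conversely, for fixed $r$ and $d$ and for
$\log q\leq b$, Theorem~\ref{th-main} gives a bound $C^b$, with $C$
independent of $q$.
\par
(2) Polynomial growth in $d$, as in Theorem~\ref{th-grh}, is also
necessary. Suppose that $X$ is projective, that $d$ is prime to $p$,
and that the $d$-torsion of the Jacobian is rational over $k$. Then
$N_1(X,d)\geq d^{2g}$, while the exponent in Theorem~\ref{th-grh} is
$4g+3+\eps$.
\par
(3) We do not know whether the power of $\log q$ can be removed from
Theorem~\ref{th-main}. Nor can we remove GRH from
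Theorem~\ref{th-grh}, since we cannot rule out unconditionally that the
trace fields have no prime ideals of small norm. Finally, the degrees
provided by Theorem~\ref{th-maeda} remain far below the size of the
family, which is what a conjecture of Maeda type would predict.

\section{Hecke fields and rational sheaves}\label{sec-hecke}

We begin with the application to unramified cusp forms.

\begin{proof}[Proof of Theorem~\ref{th-maeda}]
  Implied constants may depend on $g$ and $r$. We have $b=2g$ and
  $h=(2g+1)r^2$. Let $J$ be the Jacobian of $X$. By class field theory,
  $\Tt_1(X)$ is a group of order $|J(k)|\ll q^g$. The elements of
  $\Tt_r(X)$ are the irreducible local systems of rank $r$ on
  $X\times\bar{k}$ which are fixed by Frobenius. By Yu's
  theorem~\cite[Th.~1.1]{yu}, we have
\begin{equation}\label{eq-yu}
  |\Tt_r(X)|=q^{(g-1)r^2+1}\bigl(1+O(q^{-1/2})\bigr).
\end{equation}
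\par
We reduce to sheaves with trivial determinant. The abelianized
fundamental group of $X\times\bar{k}$ is the product, over all primes
$\ell$, of free $\Zz_{\ell}$-modules of rank at most $2g$. Each of its
characters of finite order therefore has an $r$-th root, and it has at
most $\kappa=r^{2g}$ of them. Let $X'=X_{\kappa!}$. For
$\sF\in\Tt_r(X)$, choose a geometric $r$-th root $\sL$ of $\det\sF$.
Frobenius permutes these roots, so that $\sL\in\Tt_1(X')$. The class
$$
\sG=\sF\otimes\sL^{-1}\in\Tt_r(X')
$$
has geometrically trivial determinant.
\par
Suppose that $\sF$ has reduced degree at most $d$. The stabilizer $H$
of its image in $\Tt_r(X)/\Tt_1(X)$ has index at most $d$ in $\GQ$. For
$\sigma\in H$, we have $\sigma\sG=\sG\otimes\sheaf{M}$ for some
$\sheaf{M}\in\Tt_1(X')$. Comparing determinants shows that
$\sheaf{M}^{\otimes r}$ is geometrically trivial. The orbit of $\sG$
under $H$ thus has at most $\kappa$ elements, and
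$\deg(\sG)\leq\kappa d$.
\par
A given $\sG$ arises from at most $\kappa|J(k)|$ classes $\sF$, because
$\sF=\sG\otimes\sL$ with $\sL^{\otimes r}\in\Tt_1(X)$.
By~(\ref{eq-yu}), for $q$ large, the proportion of classes of reduced
degree at most $d$ is therefore
\begin{equation}\label{eq-proportion}
  \ll q^{-(g-1)(r^2-1)}N_r(X',\kappa d).
\end{equation}
The curve $X'$ is defined over a field with $q^{\kappa!}$ elements, and
$\log(q^{\kappa!})\ll\log q$.
\par
For (1), take $d=c\log q$ with $c=(h\kappa\log 4)^{-1}$.
Theorem~\ref{th-main} gives $N_r(X',\kappa d)\ll q(\log q)^h$. Since
$(g-1)(r^2-1)\geq 3$, the proportion~(\ref{eq-proportion}) is
$O(q^{-1})$.
\par
For (2), take $d=q^{\delta}$. Theorem~\ref{th-grh} gives
$N_r(X',\kappa d)\ll q^{(2h+1)\delta+\eps}$ for every $\eps>0$, with an
implied constant that now depends also on $\delta$ and $\eps$. The
assumption on $\delta$ is precisely that
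$(2h+1)\delta<(g-1)(r^2-1)$.
\end{proof}

Next we return to the example of Katz and Kontsevich. Let $X=\Pp^1-S$,
where $S$ is an \'etale divisor of degree $4$. Deligne and
Flicker~\cite[Prop.~7.1]{df} proved that exactly $q$ classes in
$\Tt_2(X)$ have principal unipotent local monodromy at all points of
$S$. Here $b=3$ and $h=16$, and Theorems~\ref{th-main}
and~\ref{th-grh} give the following at once.

\begin{corollary}
  Among these $q$ classes, only $O_d((\log q)^{16})$ have degree at
  most $d$. All but $o(q)$ have degree at least $(\log q)/23$. Under
  GRH, for any fixed $\delta<1/33$, all but $o(q)$ have degree at least
  $q^{\delta}$.
\end{corollary}

In particular, any construction whose traces lie in fields of bounded
degree, such as one based on elliptic surfaces, can produce only a very
small part of this family.
\par
Finally, we drop the assumption of irreducibility. Deligne~\cite{del87}
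proved that a complex curve carries finitely many $\Qq$-local systems
of given rank that come from algebraic geometry. Lam~\cite{lam-bounded}
raised the question of the uniformity of such statements as the curve
varies. The following is a counterpart over finite fields, which is
uniform up to a power of $\log q$.

\begin{corollary}
  Fix $b$ and $r$. The tame pointwise pure sheaves of rank $r$ on $X$
  whose Frobenius traces, over all finite extensions of $k$, are
  rational numbers fall into $O((\log q)^{(b+1)r^2})$ geometric
  isomorphism classes.
\end{corollary}

\begin{proof}
  Such a sheaf $\sheaf{V}$ is geometrically
  semisimple~\cite[Th.~3.4.1]{weilii}, so we may replace it by its
  semisimplification. An irreducible sheaf of rank $s$ is induced from
  a geometrically irreducible sheaf on $X_j$, for some divisor $j$ of
  $s$. On $X'=X_{r!}$, we can thus write
$$
\sheaf{V}\simeq\bigoplus_i \sF_i\otimes\alpha_i^{\deg},
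$$
where each $\sF_i$ is normalized, geometrically irreducible and tame,
of some rank $r_i$.
\par
The characteristic polynomials of $\sheaf{V}$ have rational
coefficients, and all their roots are $\ell_0$-adic units. Together
with (L2), this shows that each $\alpha_i$ is algebraic and is a unit
at every place above $\ell_0$. For $\sigma\in\GQ$, we may therefore
form the semisimple sheaf
$\bigoplus_i\sigma\sF_i\otimes\sigma(\alpha_i)^{\deg}$. It has the same
traces as $\sheaf{V}$, and so it is isomorphic to $\sheaf{V}$ on $X'$.
Hence $\GQ$ permutes the classes of the $\sF_i$, and each of them has
degree at most $r$.
\par
For given ranks $r_i$, Theorem~\ref{th-main} shows that the number of
possible geometric isomorphism classes of $\sheaf{V}$ is at most
$$
\prod_i N_{r_i}(X',r)\ll(\log q)^{(b+1)\sum r_i^2}\ll
(\log q)^{(b+1)r^2}.
$$
Summing over the partitions of $r$ completes the proof.
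\end{proof}

\end{document}
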